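\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sep}{\mathcal{S}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Br}{\mathfrak{Br}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tg}{\tilde g}

\title[Periodic surfaces for toral automorphisms]{Existence of periodic surfaces for every hyperbolic toral automorphism with three stable and three unstable directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every hyperbolic toral automorphism whose stable and unstable dimensions are both at least three has a power which preserves a topologically embedded closed surface of genus at least two and acts on it as a pseudo-Anosov map. Up to passing to a power, this answers Smale's question on invariant manifolds for each of these automorphisms. No arithmetic, symplectic or pinching assumption is needed.
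\end{abstract}

\maketitle

\section{Introduction}

A \textit{hyperbolic toral automorphism} is the map of $\T^d=\R^d/\Z^d$ induced by a matrix $L\in GL(d,\Z)$ with no eigenvalue of modulus one. Its \textit{unstable} and \textit{stable dimensions} $u$ and $s$ are the numbers of eigenvalues outside and inside the unit circle, counted with multiplicity. A set $X\subseteq\T^d$ is \textit{periodic} if $L^n(X)=X$ for some $n\geq1$. The obvious periodic submanifolds are cosets of subtori. If all powers of $L$ have irreducible characteristic polynomial, the only such cosets are points and $\T^d$.

The compact invariant sets of these maps were studied by Hirsch \cite{Hi}. A small amount of regularity makes them rigid: Franks \cite{Fr2} and Ma\~n\'e \cite{Ma} showed that such a set contains a coset of a non-trivial subtorus as soon as it contains a $C^2$ arc, respectively a rectifiable arc. Without regularity they are abundant. The constructions of Hancock \cite{Hc} and Przytycki \cite{Pr} give, for a prescribed automorphism, invariant sets of intermediate topological dimensions. These constructions do not produce manifolds.

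Smale asked whether a hyperbolic toral automorphism can have a compact invariant set which is a topological manifold of positive dimension but is not a finite union of subtori (see \cite{Hi,Ba}). The simplest case is that of a closed surface, and here a natural candidate comes from a theorem of Franks \cite{Fr1}, by which a surface homeomorphism maps to any hyperbolic toral automorphism occurring as a quotient of its action on homology. Fathi \cite{Fa} proved that for suitable pseudo-Anosov homeomorphisms this map is locally injective away from the singularities. Barge and Kwapisz \cite{BK} gave conditions under which it is injective almost everywhere. On the other hand, Band \cite{Ba} found a class of examples in which local injectivity always fails at the singularities.

In these works the surface map comes first and determines the automorphism. We are concerned with Smale's question for a \textit{prescribed} automorphism: which hyperbolic matrices $L$ have a periodic closed surface of higher genus? Two new difficulties appear. In general no power of $L$ fixes a non-zero class in $H_2(\T^d)$, so the surface has to be null-homologous. Moreover the ratios between the Lyapunov exponents of $L$ are arbitrary, and taking powers does not change them.

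An \textit{embedding} of a homeomorphism $f:S\to S$ into $L$ is a topological embedding $\gamma:S\to\T^d$ with $\gamma\circ f=L\circ\gamma$. Our result is the following.

\begin{thma}\label{TA}
Let $L$ be a hyperbolic automorphism of $\T^d$ with $u\geq3$ and $s\geq3$. Then there are $n\geq1$, a closed orientable surface $S$ of genus at least two, and a pseudo-Anosov homeomorphism of $S$ which has an embedding into $L^n$. The image of $\pi_1(S)$ has finite index in $\Z^d$.
\end{thma}

By the Franks--Manning theorem \cite{Fr1,Mn}, the same holds for every Anosov diffeomorphism of a torus with $u,s\geq3$. Some condition on the dimensions is necessary: when $\min(u,s)=1$ there is no periodic surface of genus at least two, as we recall in Section 5. We do not decide which automorphisms with $\min(u,s)=2$ have one.

Our construction resembles the method by which Peres and Rodrigues \cite{PR} embed interval exchange transformations into piecewise isometries. They correct a piecewise linear curve once for every step of renormalization, obtaining a \textit{breaking sequence}. The corrections are summable because they lie in directions contracted by the Rauzy cocycle, and the limit is injective because their total size is small. For a self-inducing interval exchange, that cocycle is essentially the action of a pseudo-Anosov map on homology.

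In our setting the cocycle is given, and we build a surface map for which the total correction is small. We write a power of $L$, up to rational conjugacy, as a product of shears and realize the large shears by Dehn twists. The resulting breaking sequence is linear, and its limit is the semiconjugacy of Franks. In three of its coordinates the total correction can be made arbitrarily small. This forces two points with the same image to lie in a common subsurface at all times. In a suitable finite cover, obtained from the work of Agol \cite{Ag} and Haglund and Wise \cite{HW}, such points must shadow each other. Handel's theorem \cite{Ha} then gives injectivity.

Section 2 collects background on surfaces. In Section 3 we construct the breaking sequence and estimate its limit. In Section 4 we choose the surface map and the cover and prove Theorem \ref{tquasi}, which says that this limit is a \textit{quasi-embedding}. Theorem \ref{TA} is deduced in Section 5.

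\section{Surface homeomorphisms}

Throughout, $\Sigma=\HH/\Gamma$ is a closed oriented hyperbolic surface, and surface homeomorphisms preserve orientation. Two curves \textit{fill} if every essential closed curve has non-zero geometric intersection number with one of them.

\subsection{Pseudo-Anosov maps}
We use the following standard facts (see \cite{FM}). Every symplectic automorphism of $H_1(\Sigma;\Z)$ is induced by a homeomorphism. A homeomorphism of a closed hyperbolic surface with no periodic non-trivial conjugacy class is isotopic to a pseudo-Anosov map. A pseudo-Anosov map $\psi$ of a compact surface has no periodic non-peripheral conjugacy class, and for essential simple curves $c,c'$ the curves $\psi^k(c)$ and $c'$ fill when $k$ is large.

The product of opposite Dehn twists about two filling curves is pseudo-Anosov. Taking two curves that bound one-holed tori, we see that $\Sigma$, and every connected essential subsurface of genus at least two, supports a pseudo-Anosov mapping class acting trivially on $H_1(\Sigma;\Z)$.

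\begin{theorem}[Handel \cite{Ha}]\label{tHandel}
Let $F$ be a lift to $\HH$ of a homeomorphism of a closed surface which is isotopic to a pseudo-Anosov map, and let $f$ be the lift of that map equivariantly homotopic to $F$. For every $x\in\HH$ there is $y\in\HH$ with $\sup_{k\in\Z}\dist(f^kx,F^ky)<\infty$. If $\sup_{k\in\Z}\dist(f^kx,f^kx')<\infty$, then $x=x'$.
\end{theorem}

\subsection{Finite covers}
A subset $X$ of a group is \textit{closed} (in the profinite topology) if for every $x\notin X$ there is a finite index normal subgroup $N$ with $x\notin XN$.

\begin{theorem}[Niblo \cite{Ni}]\label{tNiblo}
The product of two finitely generated subgroups of $\Gamma$ is closed in $\Gamma$.
\end{theorem}

\begin{theorem}[Agol \cite{Ag}, Haglund--Wise \cite{HW}]\label{tHW}
Let $\Pi=\Gamma\rtimes\Z$ be the fundamental group of the mapping torus of a pseudo-Anosov map of $\Sigma$. Let $H,K_1,\dots,K_m$ be finitely generated subgroups of infinite index in $\Gamma$ such that $H\cap xK_jx^{-1}$ is trivial for all $j$ and all $x\in\Pi$. Then there are a finite index subgroup $\Pi'\leq\Pi$ and a retraction $r:\Pi'\to H\cap\Pi'$ which is trivial on $\Pi'\cap xK_jx^{-1}$ for all $j$ and all $x\in\Pi$.
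\end{theorem}

This is the theorem on trivial wall projections, stated for groups. Indeed, $\Pi$ is a closed hyperbolic $3$-manifold group by Thurston's theorem \cite{Ot}, so it is the fundamental group of a compact virtually special cube complex \cite{Ag}. The given subgroups are quasiconvex in $\Pi$ by \cite{SS}. By \cite[Proposition 5.1 and Corollary 5.8]{HW}, in some finite cover all elevations of the cores of the $K_j$ have trivial wall projection onto an elevation of the core of $H$. The canonical completion and retraction of that elevation \cite[Section 3]{HW} give $\Pi'$ and $r$. Note also that $\Pi$ is residually finite.

\subsection{Strips and regions}
A \textit{multicurve} $C$ is a finite union of disjoint, essential, pairwise non-isotopic simple closed curves, given together with disjoint closed annular neighbourhoods. The lifts of these annuli to $\HH$ are its \textit{strips}. The closures of the components of the complement of the strips are its \textit{regions}. Strips and regions are quasiconvex, and their incidence graph is a tree.

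Two distinct strips are \textit{adjacent} if they touch the same region. Let $\PP(C)$ be the set of $\Gamma$-orbits of ordered pairs of adjacent strips. Only finitely many of these orbits consist of pairs within a given distance. We say that a lift of a curve \textit{separates} two strips if its endpoints at infinity separate those of one strip from those of the other.

The \textit{carrier} $\langle x\rangle_C$ of $x\in\HH$ is the strip containing $x$, or $\{x\}$ if there is none. Let $\Sep_C(x,x')$ be the set of strips which meet every path from $x$ to $x'$. It depends only on the carriers of $x$ and $x'$. If it has more than one element, it contains an adjacent pair.

\begin{lemma}\label{lgeo}
Let $C$ and $C'$ be multicurves such that every component of $C$ fills with every component of $C'$.
\begin{enumerate}
\item[(a)] For each $r$, the intersections of the $r$-neighbourhood of a strip or region of $C$ with the $r$-neighbourhood of a strip or region of $C'$ have uniformly bounded diameter.
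\item[(b)] Outside a finite subset of $\PP(C)$, two adjacent strips do not meet a common region of $C'$, and are separated by at least three lifts of each component of $C'$.
\item[(c)] Suppose $\Sigma\setminus C$ is connected, and $\psi$ is the identity on the annuli of $C$ and is a pseudo-Anosov class on their complement. For finite sets $\PP',\PP''\subset\PP(C)$ we have $\psi^k\PP'\cap\PP''=\emptyset$ whenever $|k|$ is large.
\end{enumerate}
\end{lemma}

\begin{proof}
Strips and regions form locally finite families with finitely many orbits and cocompact stabilizers. Hence the intersections in (a) fall into finitely many orbits, and each is cocompact under the common stabilizer. That stabilizer is trivial because the curves fill. This proves (a).

A region of $C'$ which meets two adjacent strips meets the region between them at a point of each strip. By (a) the strips are then at bounded distance. For the second claim in (b) use geodesic representatives. Since the curves fill, the number of lifts of a component $c'$ of $C'$ crossing the common perpendicular of the two strips tends to infinity with its length. If such a lift also meets one of the two strips, it contains the hypotenuse of a right triangle, so it passes within distance $1$ of a foot of the perpendicular. Only boundedly many lifts do so, and all the others separate the strips.

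For (c) it suffices to show that $\psi$ has no periodic point in $\PP(C)$. Otherwise a lift of a power of $\psi$ preserves two adjacent strips and commutes with both of their stabilizers. These generate a non-abelian subgroup of the stabilizer of the region between them. This subgroup contains non-peripheral elements, which is a contradiction.
\end{proof}

\section{Breaking sequence}

From now on $L$ satisfies the hypotheses of Theorem \ref{TA}. In this section we factor powers of $L$ into shears, realize the factors on a surface and estimate the associated breaking sequence. We use the supremum norm for vectors and for functions.

\subsection{A normal form}
Replace $L$ by a power so that no quotient of two distinct eigenvalues is a root of unity. Let $\Q^d=V_1\oplus\dots\oplus V_p$ be the decomposition into cyclic subspaces given by the invariant factors, ordered so that each characteristic polynomial divides the previous one. Each $V_j$ is then cyclic for every positive power of $L$.

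The unstable and stable dimensions $u_j,s_j$ of $V_j$ are positive and non-increasing in $j$. We have $\sum_j\min(u_j,s_j)\geq3$. This is clear if $p=1$ or $p\geq3$, and if $p=2$ it follows from $u_1,s_1\geq2$. Fix integers $0\leq r_j\leq\min(u_j,s_j)$ with $\sum_jr_j=3$.

Let $\A$ be the disjoint union of $p$ \textit{chains}, the $j$-th being a copy of $\{1,\dots,\ell\}$ with $\ell=\dim V_j$. For $i\in\A$ we write $i+1$ for the next element and $h(i)$ for the first element of its chain. In the $j$-th chain define \textit{times} $\tau_1,\dots,\tau_{\ell-1}$ to be
\[
\underbrace{0,1,0,\dots,1,0}_{2r_j-1\ \text{terms}},\quad 1,2,\dots,s_j-r_j,\quad -1,-2,\dots,-(u_j-r_j)
\]
if $r_j\geq1$, and $1,\dots,s_j,-1,\dots,-(u_j-1)$ if $r_j=0$. Consecutive times are distinct, there are exactly $s_j-1$ ascents, and exactly $r_j$ times are zero. Put
\[
I=\{i\in\A:\tau_i=0\},\qquad J=\{i\in\A:i\neq h(i)\}.
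\]
Then $I$ has three elements, and $i+1\notin I$ whenever $i\in I$.

Given integers $M\geq1$ and $(a_i)_{i\in J}$, put $m_i=M$ for $i\in I$ and $m_i=1$ otherwise. With $(e_i)$ the standard basis of $\R^\A$, define
\[
U_\tau x=x+\sum_{\tau_i=\tau}m_ix_ie_{i+1}\quad(|\tau|\leq d),\qquad U_*x=x+\sum_{i\in J}a_ix_ie_{h(i)},
\]
and
\begin{equation}\label{eA}
G_+=U_d\cdots U_1,\qquad G_-=U_{-1}\cdots U_{-d},\qquad A=G_-U_*G_+U_0 .
\end{equation}
The matrices $G_\pm$ depend neither on $M$ nor on the $a_i$. We call $(a_i)$ \textit{dominant} if in every chain
\begin{equation}\label{edom}
2+\sum_{1<i<\ell}|a_i|\leq2^{-d-1}|a_\ell| .
\end{equation}

The next lemma is an integral version of pole assignment in linear control theory.

\begin{lemma}\label{lnormal}
For all integers $M,Q\geq1$ there are $n\geq1$ and a dominant family $(a_i)$ of multiples of $Q$ such that $A$ is conjugate to $L^n$ over $\Q$.
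\end{lemma}

\begin{proof}
We work in the $j$-th chain. The matrix $A$ is conjugate to $A'=U_*G_+U_0G_-$. Let $x_i$ be the coordinate functionals and let $t$ act on functionals by composition with $A'$. Each coordinate is changed by just one factor of $A'$, so
\[
(t-1)x_{i+1}=m_it^{\epsilon_i}x_i\quad(i<\ell),\qquad (t-1)x_1=t\sum_{i=2}^\ell a_ix_i .
\]
Here $\epsilon_i=1$ if $i\geq2$ and $\tau_i>\tau_{i-1}$, and $\epsilon_i=0$ otherwise. Put $\mu_i=m_1\cdots m_{i-1}$ and $k_i=1+\epsilon_1+\dots+\epsilon_{i-1}$. The first relations give
\[
x_i=(\mu_i/\mu_\ell)\,t^{k_i-k_\ell}(t-1)^{\ell-i}x_\ell .
\]
Thus $x_\ell$ is a cyclic vector for $t$, and by the last relation the characteristic polynomial is
\begin{equation}\label{echar}
(t-1)^\ell-\sum_{i=2}^\ell a_i\mu_i\,t^{k_i}(t-1)^{\ell-i}.
\end{equation}

For $i\geq2$ we have $1\leq k_i\leq i-1$, and the polynomials $t^{k_i}(t-1)^{\ell-i}$ vanish to different orders at $1$. They therefore form a basis of the rational span of $t,\dots,t^{\ell-1}$. The last of them is $t^{s_j}$.

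Let $\chi_n$ be the characteristic polynomial of $L^n|V_j$. For any $Q'\geq3$ there are arbitrarily large $n$ with $L^n\equiv\mathrm{Id}$ modulo $Q'$. For such $n$ the polynomial $\chi_n-(t-1)^\ell$ is divisible by $Q'$, and its constant term vanishes. If $Q'$ is sufficiently divisible, it follows that $\chi_n$ equals \eqref{echar} for some $a_i\in Q\Z$.

As $n\to\infty$, the coefficient of $t^{s_j}$ in $\chi_n$ is asymptotic in modulus to the $n$-th power of the product of the unstable eigenvalues of $L|V_j$. All other coefficients are of smaller order. The $a_i$ with $i<\ell$ are fixed affine functions of these other coefficients, whereas $a_\ell$ involves the coefficient of $t^{s_j}$. Hence \eqref{edom} holds for large $n$, in all chains at once. Finally, cyclic matrices with the same characteristic polynomial are conjugate.
\end{proof}

Let $(W_r)_{r\in\Z}$ be the sequence of period $q=2d+2$ which starts at $r=0$ with
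\[
U_0,\ U_1,\dots,U_d,\ U_*,\ U_{-d},\dots,U_{-1}.
\]
The reason for this normal form is that errors propagate through it with bounds independent of $M$ and $n$.

\begin{lemma}\label{lshadow}
There is $C_0$, depending only on $d$, with the following property. If $(a_i)$ is dominant and $(\delta_r)_{r\in\Z}$ is a bounded sequence in $\R^\A$ with $\|\delta_{r+1}-W_r\delta_r\|\leq1$, then $\|\delta_r\|\leq C_0$ for all $r$, and $|\delta_0(i)|\leq C_0/M$ for $i\in I$.
\end{lemma}

\begin{proof}
Fix a chain, and put $\Delta_i=\sup_r|\delta_r(i)|$ and $\Delta=\max_i\Delta_i$. Say that $i$ is \textit{read} at step $r$ if $W_r$ is the factor $U_{\tau_i}$, or the factor $U_*$ when $i=\ell$. The $i$-th coordinate changes by at most $1$ at all steps except one in each period. Between two exceptional steps it is read. So $\Delta_i$ exceeds the supremum of $|\delta_r(i)|$ over reading steps by at most $q$.

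When $i<\ell$ is read we have
\begin{equation}\label{eread}
m_i|\delta_r(i)|\leq2\Delta_{i+1}+1 .
\end{equation}
Hence $\Delta_i\leq2\Delta_{i+1}+q+1$, and so $\Delta\leq2^d(\Delta_\ell+q+1)$. When $\ell$ is read we have
\[
|a_\ell||\delta_r(\ell)|\leq1+\Big(2+\sum_{1<i<\ell}|a_i|\Big)\Delta ,
\]
so $\Delta_\ell\leq q+1+2^{-d-1}\Delta$ by \eqref{edom}. Together these give $\Delta\leq2^{d+2}(q+1)$. The second claim follows from \eqref{eread} with $r=0$.
\end{proof}

\subsection{Twist systems}
Let $\Sigma$ have genus $2d+2$. Choose a symplectic basis of $H_1(\Sigma;\Z)$ containing pairs $\alpha_i,\beta_i$ and $\alpha_i',\beta_i'$ for $i\in\A$. Define the surjective \textit{period homomorphism} $z:\Gamma\to\Z^\A$ by $z_i(\omega)=\langle\alpha_i,\omega\rangle$. For every $G\in GL(\A,\Z)$ there is a homeomorphism $\varphi$ with $z\circ\varphi_*=Gz$, since $G$, acting on the span of the $\beta_i$, extends to a symplectic automorphism.

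Let $I'\subset\A$ and $\sigma:I'\to\A\setminus I'$. A \textit{twist system} for $(z,I',\sigma)$ is a multicurve with connected complement which has two components $c_i^\pm$ of each \textit{type} $i\in I'$, and whose annuli have coordinates $(\theta,t)\in\R/\Z\times[0,1]$ such that:
\begin{enumerate}
\item[i)] the $\theta$-circle of an annulus of type $i$ has period $e_{\sigma(i)}$;
\item[ii)] for $i\in I'$, $z_i$ counts crossings of the annuli of type $i$, positively in the direction of increasing $t$.
\end{enumerate}
Twist systems exist. Indeed, the classes
\[
c_i^+=\alpha_i+\beta_{\sigma(i)}+\alpha_i',\qquad c_i^-=-\beta_{\sigma(i)}-\alpha_i'\qquad(i\in I')
\]
form a basis of a primitive isotropic sublattice, so they are represented by disjoint simple curves with connected complement. They satisfy $c_i^++c_i^-=\alpha_i$ and $z(c_i^\pm)=\pm e_{\sigma(i)}$, and it only remains to choose the directions of $\theta$ and $t$. The complement has genus at least two.

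We call $(B,E,g)$ \textit{admissible} if $B$ is a twist system for $(z,I,i\mapsto i+1)$, $E$ is a twist system for $(G_+z,J,h)$, and $g$ is a homeomorphism of $\Sigma$ with $z\circ g_*=G_-G_+z$. By the preceding remarks such triples exist. They remain admissible when $E$ is moved by, or $g$ is composed with, a homeomorphism acting trivially on homology.

Fix an admissible triple, a lift $\tg$ of $g$, and a continuous map $\iota:\HH\to\R^\A$ with $\iota(\omega x)=\iota(x)+z(\omega)$ for $\omega\in\Gamma$. For $i\in I$, the regions of the multicurve $c_i^+\cup c_i^-\subset B$ are called \textit{plates} of type $i$. Their images under $\tg^{-1}$ are called \textit{outgoing plates}.

Fix a base region of $B$ and one of $E$. For $i\in I$ let $\xi_i^0:\HH\to\R$ be the continuous function which vanishes on the base region, is constant on each plate of type $i$, and equals $t$ plus a constant on each strip of type $i$. It takes integer values on these plates, and $\xi_i^0-\iota_i$ is bounded by ii). For $i\in J$ define $\zeta_i$ in the same way from $E$. Then $\zeta_i-(G_+\iota)_i$ is bounded.

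Now let $N$ be a finite index normal subgroup of $\Gamma$ normalized by $\tg$, and put $S=\HH/N$. For $i\in I$ choose a continuous $N$-invariant function $\eta_i:\HH\to[0,1)$ which is a rational constant on each plate of type $i$ and is affine in $t$ on each strip of type $i$. We require that it vanish on the base region and take different values on plates of type $i$ that are not $N$-equivalent. Put $\xi_i=\xi_i^0+\eta_i$. Then there is $\varepsilon>0$ such that
\begin{equation}\label{egap}
\text{two plates of type $i$ on which $\xi_i$ differs by less than $\varepsilon$ are $N$-equivalent.}
\end{equation}

On an annulus of $S$ of type $i$ over $B$, the function $\xi_i$ has a rational slope $\kappa$ in $t$, and $\theta$ is defined modulo an integer. Twist this annulus by $(\theta,t)\mapsto(\theta+M\kappa t,t)$. Similarly, twist each annulus of type $i$ over $E$ by $(\theta,t)\mapsto(\theta+a_it,t)$. There is $Q\geq1$ such that all these maps fix the boundaries of the annuli when $M$ and the $a_i$ are multiples of $Q$, which we assume. Extending by the identity gives two multitwists of $S$. Let $T_B$ and $T_E$ be their lifts to $\HH$ which fix the respective base regions pointwise, and put
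\begin{equation}\label{eF}
F=\tg\circ T_E\circ T_B .
\end{equation}

Let $\iota_B$ be $\iota$ with the coordinates $i\in I$ replaced by $\xi_i$. Let $\iota_E$ be $G_+\iota$ with the coordinates $i\in J$ replaced by $\zeta_i$.

\begin{lemma}\label{ltwist}
There is $C_1$, independent of $N$, $\eta_i$, $M$ and $a_i$, which bounds the norms of
\[
\iota-\iota_B,\quad G_+\iota-\iota_E,\quad \iota\circ\tg-G_-G_+\iota,\quad \iota\circ T_B-U_0\iota_B,\quad G_+\iota\circ T_E-U_*\iota_E .
\]
\end{lemma}

\begin{proof}
The first three are $\Gamma$-invariant, up to the terms $\eta_i\in[0,1)$. For the fourth it is enough to bound
\[
\Theta=\iota\circ T_B-\iota-M\sum_{i\in I}\xi_ie_{i+1}.
\]
On each region of $B$ the map $T_B$ is an element of $N$, so $\Theta$ is constant there. On a strip of type $i$ the function $\rho=\iota-\theta e_{i+1}$ is $1$-periodic in $\theta$ by i), and $\Theta$ equals a constant plus $\rho(\theta+M\kappa t,t)-\rho(\theta,t)$. This difference vanishes for $t=0$ and $t=1$. Since $\Theta$ vanishes on the base region, it vanishes on all regions, and on strips it is bounded by the oscillation of $\rho$. The last bound is proved in the same way.
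\end{proof}

\subsection{The breaking operator}
Suppose that $A$ is hyperbolic, with spectral projections $p^u$ and $p^s$. By Lemma \ref{ltwist} the defect $e=\iota\circ F-A\iota$ is bounded, although not uniformly in the parameters. The homomorphism $\nu\mapsto z(F\nu F^{-1})-Az(\nu)$ on $N$ is therefore bounded, and so it vanishes. Thus $e$ is $N$-invariant and the lattice $\Lambda=z(N)$ is $A$-invariant. For the same reason, each of $T_B$, $T_E$ and $\tg$ normalizes
\[
N^0=N\cap\ker z .
\]

In analogy with \cite{PR}, we define the \textit{breaking operator} and the \textit{breaking sequence} by
\[
\Br(\gamma)=A^{-1}p^u\,\gamma\circ F+Ap^s\,\gamma\circ F^{-1},\qquad\gamma^{(0)}=\iota,\qquad\gamma^{(k+1)}=\Br(\gamma^{(k)}).
\]
The corrections
\[
\gamma^{(k+1)}-\gamma^{(k)}=A^{-k-1}p^u\,e\circ F^k-A^kp^s\,e\circ F^{-k-1}
\]
decay exponentially. Hence the sequence converges uniformly to a continuous map $\gamma:\HH\to\R^\A$, which is the semiconjugacy of \cite{Fr1}. It satisfies
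\begin{equation}\label{egamma}
\gamma\circ F=A\gamma,\qquad\|\gamma-\iota\|<\infty,\qquad\gamma(\nu x)=\gamma(x)+z(\nu)\quad(\nu\in N).
\end{equation}

The following lemma shows that the total correction is small in the three coordinates of $I$, and uniformly bounded in the others.

\begin{lemma}\label{lbreak}
There is $K$, independent of $N$, $\eta_i$, $M$ and $a_i$, such that the following holds when $A$ is hyperbolic and $(a_i)$ is dominant.
\begin{enumerate}
\item[(a)] For $i\in I$ we have $\|\gamma_i-\xi_i\|\leq K/M$.
\item[(b)] If $\gamma(x)=\gamma(x')$ and $T$ is $T_B$ or $T_ET_B$, then $\|\iota(Tx)-\iota(Tx')\|\leq K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in\HH$ put $y=T_Bx$ and $w=T_Ey$, and consider the $q$ vectors
\begin{gather*}
\iota_B(x),\quad\iota(y),\quad U_1\iota(y),\ \dots,\ U_{d-1}\cdots U_1\iota(y),\\
\iota_E(y),\quad G_+\iota(w),\quad U_{-d}G_+\iota(w),\ \dots,\ U_{-2}\cdots U_{-d}G_+\iota(w).
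\end{gather*}
Concatenating these lists along the $F$-orbit of $x$ gives a sequence $(v_r)_{r\in\Z}$ with $v_0=\iota_B(x)$. By Lemma \ref{ltwist}, $\|v_{r+1}-W_rv_r\|\leq2C_1$. Define $(v_r^*)$ by $v_0^*=\gamma(x)$ and $v_{r+1}^*=W_rv_r^*$. By \eqref{egamma} the difference $v_r-v_r^*$ is bounded along multiples of $q$, hence for all $r$.

Lemma \ref{lshadow} now gives (a), as well as $\|v_r-v_r^*\|\leq2C_0C_1$. Since $(v_r^*)$ depends only on $\gamma(x)$, and $G_+$ is a fixed invertible matrix, (b) follows.
\end{proof}

\section{Existence of a quasi-embedding}

The map $\gamma$ need not be injective on $S$, since $F$ is not the pseudo-Anosov representative of its class. Borrowing a term from \cite{PR} for a different weakening of embedding, we call $\gamma$ a \textit{quasi-embedding} if $\gamma(x)=\gamma(x')$ implies that
\[
\sup_{k\in\Z}\dist(F^kx,F^k\nu x')<\infty\quad\text{for some }\nu\in N .
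\]

\begin{theorem}\label{tquasi}
The data of Section 3 can be chosen so that $A$ is conjugate over $\Q$ to a positive power of $L$, the homeomorphism of $S$ induced by $F$ is isotopic to a pseudo-Anosov map, and $\gamma$ is a quasi-embedding.
\end{theorem}

We prepare the proof with four lemmas. The first fixes the admissible triple. Its main point is that the curves preceding a twist and the curves following it join different pairs of strips.

\begin{lemma}\label{lchoice}
There are an admissible triple $(B,E,g)$ and $R_0>0$ with the following properties.
\begin{enumerate}
\item[(a)] Every component of $E$ fills with every component of $B$ and of $g^{-1}B$.
\item[(b)] For components $c,c'$ of $B$, any two adjacent $E$-strips are separated by three lifts of $c$ or by three lifts of $g^{-1}c'$. For components $c,c'$ of $E$, any two adjacent $B$-strips are separated by three lifts of $gc$ or by three lifts of $c'$.
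\item[(c)] Suppose $x,x'$ lie in one plate, $p,p'$ lie in one outgoing plate, $\langle x\rangle_E=\langle p\rangle_E$ and $\langle x'\rangle_E=\langle p'\rangle_E$. Then $\#\Sep_E(x,x')\leq1$, and both $\dist(x,x')$ and $\dist(p,p')$ are at most $R_0$.
\item[(d)] Suppose $\dist(\tg^{-1}x,\tg^{-1}x')\leq R_0$, $\dist(p,p')\leq R_0$, $\langle x\rangle_B=\langle p\rangle_B$ and $\langle x'\rangle_B=\langle p'\rangle_B$. Then $\#\Sep_B(x,x')\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Using high powers of a homologically trivial pseudo-Anosov map, first on $E$ and then on $g$, we obtain an admissible triple $(B,E,g_0)$ satisfying (a). Let $\psi_B$ and $\psi_E$ be homologically trivial maps as in Lemma \ref{lgeo}(c) for $B$ and $E$. We take
\[
g_1=g_0\psi_E^a,\qquad g=\psi_B^bg_1,
\]
choosing first $a$ and then $b$. Property (a) persists. Neither $g^{-1}B=\psi_E^{-a}g_0^{-1}B$ nor the family of outgoing plates depends on $b$.

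By Lemma \ref{lgeo}(b) and (c), for large $a$ the first half of (b) holds, and no two adjacent $E$-strips both meet a plate $P$ and both meet an outgoing plate $P'$. Fix such an $a$.

In the situation of (c), every strip in $\Sep_E(x,x')=\Sep_E(p,p')$ meets both the plate $P$ and the outgoing plate $P'$. So there is at most one such strip. If both carriers are points, all four points lie in $P\cap P'$. If both are strips, they are the same strip $Y$, and the two pairs lie in $P\cap Y$ and $P'\cap Y$. In either case Lemma \ref{lgeo}(a) bounds the distances.

In the remaining case we may assume $x,p\in Y$ and $x'=p'$. By quasiconvexity, the sides of the geodesic triangle with vertices $x,x',p$ stay uniformly close to $P$, $P'$ and $Y$ respectively. Some point is therefore uniformly close to all three sets. By Lemma \ref{lgeo}(a) it is uniformly close to all three vertices. This proves (c), with $R_0$ independent of $b$.

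Choose $R_1$ so that lifts of $g_1$ send sets of diameter at most $R_0$ to sets of diameter at most $R_1$. Suppose that in (d) the set $\Sep_B(x,x')=\Sep_B(p,p')$ contains two adjacent strips. They are at distance at most $R_0$. They are also the images, under a lift of $\psi_B^b$, of two adjacent strips at distance at most $R_1$. By Lemma \ref{lgeo}(c) this is impossible for large $b$. Since $gE=\psi_B^bg_0E$, the second half of (b) also holds for large $b$.
\end{proof}

We keep this triple from now on. The next lemma is a ping-pong argument with intersection numbers. It applies in every cover and for all twisting numbers.

\begin{lemma}\label{lconvex}
The map $g$, and every homeomorphism of a cover $S$ induced by \eqref{eF}, is isotopic to a pseudo-Anosov map. A non-trivial element of $\Gamma$ which stabilizes a plate stabilizes neither a set $\tg^kP$, with $P$ a plate and $k\neq0$, nor a set $\tg^kY$, with $Y$ an $E$-strip and $k\in\Z$.
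\end{lemma}

\begin{proof}
For an essential closed curve $\omega$ in $S$ and a multicurve $C$ in $\Sigma$, let $i(\omega,C)$ be the number of lifts of $C$ crossed by the axis of $\omega$ in one period. We use the same letters for maps of $\HH$ and the maps they induce on $S$. We claim that for components $c,c'$ of $B$,
\begin{equation}\label{econv}
i(\omega,c)+i(gT_E\omega,c')\geq3\,i(\omega,E).
\end{equation}

The $E$-strips crossed by the axis of $\omega$ form $i(\omega,E)$ consecutive adjacent pairs per period. The axis of $T_E\omega$ crosses their images under $T_E$. These represent the same elements of $\PP(E)$, because $T_E$ is a deck transformation on each region. A lift which separates one consecutive pair crosses the axis and separates no other consecutive pair. So by Lemma \ref{lchoice}(b), each pair contributes at least three to $i(\omega,c)$ or to $i(T_E\omega,g^{-1}c')$. This proves \eqref{econv}. In the same way, for components $c,c'$ of $E$,
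\[
i(g^{-1}\omega,c)+i(T_B\omega,c')\geq3\,i(\omega,B).
\]

Choose any components $c_{2k}$ of $B$ and $c_{2k+1}$ of $E$, and put
\[
n_{2k}=i(F^k\omega,c_{2k}),\qquad n_{2k+1}=i(T_BF^k\omega,c_{2k+1}).
\]
A multitwist does not change intersection numbers with its own curves, so $n_{j-1}+n_{j+1}\geq3n_j$ for all $j\in\Z$. By Lemma \ref{lchoice}(a), no two consecutive terms vanish. Taking the supremum shows that the sequence is unbounded. Taking the maximum between two zeros shows that it has at most one zero.

With constant choices of components, unboundedness shows that $\omega$ is not periodic. The argument also applies to $S=\Sigma$ with trivial twists, where $F=\tg$. This proves the first assertion. An element contradicting the second would give, in this case, a sequence with two zeros.
\end{proof}

We now choose the cover. The next lemma says that a closed quadrilateral in $S$, made of a plate, an outgoing plate and two carriers, has two short sides. It matters that the bound $R$ is fixed before the depth of the cover.

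\begin{lemma}\label{lcover}
There is $R>0$ such that every finite index subgroup $N_1\leq\Gamma$ contains a finite index normal subgroup $N$ of $\Gamma$, normalized by $\tg$, with the following property. Suppose $y,y'$ lie in a plate $P$, $w,w'$ lie in an outgoing plate $P'$, $w\in N\langle y\rangle_E$ and $w'\in N\langle y'\rangle_E$. Then there are $\nu,\nu'\in N$ with
\[
\nu y'\in P,\quad\dist(y,\nu y')\leq R,\qquad\nu'w'\in P',\quad\dist(w,\nu'w')\leq R .
\]
\end{lemma}

\begin{proof}
Let $\Pi=\langle\Gamma,\tg^2\rangle$, the group of the mapping torus of $g^2$. Choose representatives for the finitely many $\Gamma$-orbits of plates. Let $\mathcal H_+$ be the set of their stabilizers in $\Gamma$, and put $\mathcal H_-=\tg^{-1}\mathcal H_+\tg$.

\textit{Step 1.} Let $H\in\mathcal H_+$. By Lemma \ref{lconvex}, Theorem \ref{tHW} applies to $H$ and the stabilizers of the sets $\tg^kP$ with $k$ odd and $\tg^kY$ with $k\in\Z$, where $P$ is a plate and $Y$ an $E$-strip. These stabilizers form finitely many conjugacy classes in $\Pi$. We obtain a retraction $r_H:\Pi_H\to H\cap\Pi_H$.

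Let $\Xi_+$ be the intersection of all $\Pi$-conjugates of the groups $\ker r_H$, $H\in\mathcal H_+$, and put $\Xi_-=\tg^{-1}\Xi_+\tg$. Only finitely many conjugates occur, since $\ker r_H$ is normal in $\Pi_H$. Hence the stabilizers of outgoing plates and of $E$-strips have finite image in $\Pi/\Xi_+$. Likewise, the stabilizers of plates and of $E$-strips have finite image in $\Pi/\Xi_-$.

For $H\in\mathcal H_+$ we have $H\cap\Xi_+=\{1\}$. The subgroup $\Xi_+$ is closed, because $\Pi$ is residually finite. If $H'$ has finite index in $H\cap\Pi_H$, then
\[
H'\Xi_+=\{x\in\Pi_H:\ r_H(x)\in H',\ r_H(x)^{-1}x\in\Xi_+\}.
\]
This set is closed, since homomorphisms are continuous in the profinite topology. Taking finite unions of translates, we see that $H'\Xi_+$ is closed for every finite index subgroup $H'$ of $H$. The same statements hold for $\mathcal H_-$ and $\Xi_-$.

\textit{Step 2.} Choose a compact set $\Omega$ with $\Gamma\Omega=\HH$, so large that each representative plate, its image under $\tg^{-1}$, and each of a set of representative $E$-strips is covered by the translates of $\Omega$ under its own stabilizer. Let $X_+$ be the set of products $\omega^{-1}\omega'$, with $\omega,\omega'\in\Gamma$, such that $\omega\Omega$ and $\omega'\Omega$ meet a common $E$-carrier or a common outgoing plate. Define $X_-$ in the same way with plates instead of outgoing plates.

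The set $X_+$ lies in finitely many two-sided translates of stabilizers of $E$-strips and outgoing plates, and similarly for $X_-$. By Step 1 there are finite sets $\Phi_\pm$ with $X_\pm^3\subseteq\Phi_\pm\Xi_\pm$. For every $H\in\mathcal H_\pm$ and $\phi\in\Phi_\pm\cap H\Xi_\pm$ choose $\omega_{H,\phi}\in H\cap\phi\,\Xi_\pm$. Let $R$ bound the diameters of the finitely many sets $\Omega\cup\omega_{H,\phi}\Omega$.

\textit{Step 3.} We may assume that $N_1$ is characteristic in $\Gamma$. For $H\in\mathcal H_\pm$ the subgroup $H\cap N_1\cap\Xi_\mp$ has finite index in $H$. By Step 1, all sufficiently small finite index normal subgroups $N_\pm$ of $\Pi$ containing $\Xi_\pm$ satisfy
\begin{equation}\label{eN}
H\cap N_\pm\subseteq N_1\cap\Xi_\mp,\qquad\Phi_\pm\cap HN_\pm=\Phi_\pm\cap H\Xi_\pm\qquad(H\in\mathcal H_\pm).
\end{equation}
Choose them with $N_-=\tg^{-1}N_+\tg$, and put $N=N_1\cap N_+\cap N_-$. This group is normalized by $\Gamma$ and $\tg$. By \eqref{eN}, $H\cap N_\pm\subseteq N$ for $H\in\mathcal H_\pm$.

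Let $y,y',w,w'$ be as in the statement. After translating by $\Gamma$, we may assume that $P$ is a representative with stabilizer $H\in\mathcal H_+$, that $y\in\Omega$, and that $y'\in\omega\Omega$ with $\omega\in H$. We can pass from $y$ to an $N$-translate of $y'$ through a carrier, an outgoing plate and another carrier. Hence $\omega\in NX_+^3$, so $\omega\in\phi N_+$ for some $\phi\in\Phi_+$. By \eqref{eN}, $\phi\in H\Xi_+$, and
\[
\nu=\omega_{H,\phi}\,\omega^{-1}\in H\cap N_+\subseteq N .
\]
Then $\nu y'\in P\cap\omega_{H,\phi}\Omega$, as required. Exchanging the signs $+$ and $-$ gives $\nu'$.
\end{proof}

The last lemma follows a pair of nearby points through a single multitwist.

\begin{lemma}\label{lstep}
For each $R_2>0$ there is a finite index normal subgroup $N_1\leq\Gamma$ such that the following holds whenever $N\leq N_1$. Let $C$ be $B$ or $E$, and suppose that $x,x'\in\HH$ and $\nu\in N$ satisfy
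\[
\dist(x,x')\leq R_2,\qquad\dist(T_Cx,\nu T_Cx')\leq R_2 .
\]
\begin{enumerate}
\item[(a)] Some $\Gamma$-translate $(p,p')$ of the pair $(T_Cx,\nu T_Cx')$ satisfies $\langle p\rangle_C=\langle x\rangle_C$ and $\langle p'\rangle_C=\langle x'\rangle_C$.
\item[(b)] If $\#\Sep_C(x,x')\leq1$ and $\nu\in N^0$, then $\nu=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The multitwist preserves every annulus of $S$ and fixes all other points. We may therefore write $T_Cx=\mu x_+$ and $T_Cx'=\mu'x_+'$, with $\mu,\mu'\in N$, $x_+\in\langle x\rangle_C$ and $x_+'\in\langle x'\rangle_C$. Then $\nu_1=\mu^{-1}\nu\mu'\in N$ satisfies $\dist(x_+,\nu_1x_+')\leq R_2$. Let $Z$ and $Z'$ be the stabilizers in $\Gamma$ of the two carriers. They are cyclic or trivial.

Translate by $\Gamma$ so that $x$, and hence $x'$, lies in a fixed compact set. This conjugates $\nu_1$ within $N$. There are then finitely many possibilities for $(Z,Z')$, and $\nu_1\in Z\phi Z'$ with $\phi$ in a finite set depending only on $R_2$. By Theorem \ref{tNiblo} we can choose $N_1$ so that, in each of these cases, $\phi\in ZZ'N_1$ implies $\phi\in ZZ'$. Thus $\nu_1=\omega\omega'$ with $\omega\in Z$ and $\omega'\in Z'$. The pair $(\omega^{-1}x_+,\omega'x_+')$ proves (a).

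If $\Sep_C(x,x')$ is empty, both points lie in the interior of one region. Then $\mu=\mu'$ and $\nu_1=1$, so $\nu=1$. Suppose instead that $\Sep_C(x,x')=\{Y\}$, and let $Z_Y$ be the stabilizer of $Y$. Both points lie in the union of $Y$ and its two neighbouring regions, and $Z,Z'\subseteq Z_Y$. Let $\mu_0\in N$ agree with $T_C$ on one of these regions. Then $\mu_0^{-1}T_C$ preserves $Y$ and agrees with an element of $Z_Y$ on the other region. Hence $\mu,\mu'\in\mu_0Z_Y$, and so $\nu\in\mu_0Z_Y\mu_0^{-1}$. By property i) of twist systems, $z$ is injective on this group. This proves (b).
\end{proof}

We can now prove Theorem \ref{tquasi}. After fixing the parameters, we show that two points with the same image lie in equivalent plates at all times. We then find nearby lifts at each time and check that these lifts form a pair of orbits.

\begin{proof}[Proof of Theorem \ref{tquasi}]
Let $K$, $R_0$ and $R$ be given by Lemmas \ref{lbreak}, \ref{lchoice} and \ref{lcover}. Choose $R_2\geq\max(R,R_0)$ so that $\tg$ sends pairs at distance at most $R_0$ to pairs at distance at most $R_2$. Choose an integer
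\begin{equation}\label{eD}
D>K+\sup\{\|\iota(p)-\iota(p')\|:\dist(p,p')\leq R_2\}.
\end{equation}
Take $N_1$ from Lemma \ref{lstep}, and shrink it so that $z(N_1)\subseteq D\Z^\A$. Take $N\leq N_1$ from Lemma \ref{lcover}. Choose the functions $\eta_i$; these determine $\varepsilon$ and $Q$. Let $M>2K/\varepsilon$ be a multiple of $Q$, and finally take $n$ and $(a_i)$ from Lemma \ref{lnormal}. By that lemma and Lemma \ref{lconvex}, it remains to show that $\gamma$ is a quasi-embedding.

Suppose $\gamma(x)=\gamma(x')$. For $k\in\Z$ put
\[
x_k=F^kx,\qquad y_k=T_Bx_k,\qquad w_k=T_Ey_k,
\]
so that $x_{k+1}=\tg w_k$. Define $x_k',y_k',w_k'$ in the same way. Then $\gamma(x_k)=\gamma(x_k')$ for all $k$.

\textit{Step 1.} Each point lies in at most one $B$-strip, and there are three types. So for some $i\in I$, both $x_k$ and $x_k'$ lie in plates of type $i$. This is where the hypothesis $u,s\geq3$ is used. By Lemma \ref{lbreak}(a),
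\[
|\xi_i(x_k)-\xi_i(x_k')|\leq2K/M<\varepsilon ,
\]
so these plates are $N$-equivalent by \eqref{egap}.

The map $T_B$ sends each plate to an $N$-translate of itself. Thus $y_k,y_k'$ lie in $N$-equivalent plates. Applying $\tg^{-1}$ at time $k+1$ shows that $w_k,w_k'$ lie in $N$-equivalent outgoing plates. Also $w_k\in N\langle y_k\rangle_E$ and $w_k'\in N\langle y_k'\rangle_E$.

Lemma \ref{lcover} therefore gives points $\hat y_k\in Ny_k'$ and $\hat w_k\in Nw_k'$ such that $y_k,\hat y_k$ lie in one plate, $w_k,\hat w_k$ lie in one outgoing plate, and both pairs are at distance at most $R$. If $\hat y_k=\nu y_k'$, then by Lemma \ref{lbreak}(b) and \eqref{eD},
\[
\|z(\nu)\|\leq\|\iota(\hat y_k)-\iota(y_k)\|+\|\iota(y_k)-\iota(y_k')\|<D .
\]
Hence $z(\nu)=0$. The same applies to $\hat w_k$, so
\begin{equation}\label{ezero}
\hat y_k\in N^0y_k',\qquad\hat w_k\in N^0w_k' .
\end{equation}

\textit{Step 2.} Since $T_E$ normalizes $N^0$, \eqref{ezero} gives $\hat w_k=\nu T_E\hat y_k$ with $\nu\in N^0$. By Lemma \ref{lstep}(a), a translate of $(w_k,\hat w_k)$ has the same $E$-carriers as $(y_k,\hat y_k)$. Lemma \ref{lchoice}(c) now shows that $\#\Sep_E(y_k,\hat y_k)\leq1$ and
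\begin{equation}\label{eshort}
\dist(y_k,\hat y_k)\leq R_0,\qquad\dist(w_k,\hat w_k)\leq R_0 .
\end{equation}
By Lemma \ref{lstep}(b), $\hat w_k=T_E\hat y_k$.

\textit{Step 3.} Put $\hat x_k=\tg\hat w_{k-1}\in N^0x_k'$. By \eqref{eshort}, $\dist(x_k,\hat x_k)\leq R_2$. As before, $\hat y_k=\nu T_B\hat x_k$ with $\nu\in N^0$, and a translate of $(y_k,\hat y_k)$ has the same $B$-carriers as $(x_k,\hat x_k)$. By \eqref{eshort} and Lemma \ref{lchoice}(d), $\#\Sep_B(x_k,\hat x_k)\leq1$. Lemma \ref{lstep}(b) gives $\hat y_k=T_B\hat x_k$.

Steps 2 and 3 show that $\hat x_{k+1}=F\hat x_k$ for all $k\in\Z$. Since $\hat x_0\in Nx'$ and $\dist(x_k,\hat x_k)\leq R_2$, the map $\gamma$ is a quasi-embedding.
\end{proof}

\section{Existence of embeddings of pseudo-Anosov maps into toral automorphisms}

We keep the data provided by Theorem \ref{tquasi}. It remains to replace $F$ by its pseudo-Anosov representative, and then to pass from $\R^\A/\Lambda$ to the given torus.

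\begin{theorem}\label{tembed}
The pseudo-Anosov map of $S$ isotopic to the map induced by $F$ has an embedding into the automorphism $A$ of $\R^\A/\Lambda$. This embedding is surjective on fundamental groups.
\end{theorem}

\begin{proof}
Let $f$ be the lift of the pseudo-Anosov map which is equivariantly homotopic to $F$. The two maps induce the same automorphism of $N$, so $\iota\circ f-A\iota$ is $N$-invariant. The breaking sequence for $f$ therefore converges to a map $\gamma_f$ satisfying \eqref{egamma} with $f$ in place of $F$. It descends to a semiconjugacy $S\to\R^\A/\Lambda$ which induces the surjection $z:N\to\Lambda$. Since $S$ is compact, we only have to prove that $\gamma_f(x)=\gamma_f(x')$ implies $x\in Nx'$.

By Theorem \ref{tHandel} there are $y,y'$ whose $F$-orbits stay at bounded distance from the $f$-orbits of $x,x'$ respectively. The sequence
\[
A^k(\gamma_f(x)-\gamma(y))=\gamma_f(f^kx)-\gamma(F^ky),\qquad k\in\Z,
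\]
is bounded. As $A$ is hyperbolic, $\gamma_f(x)=\gamma(y)$. Likewise $\gamma_f(x')=\gamma(y')$, so $\gamma(y)=\gamma(y')$.

By Theorem \ref{tquasi}, there is $\nu\in N$ such that the $F$-orbits of $y$ and $\nu y'$ stay at bounded distance. Since $f^k\nu f^{-k}=F^k\nu F^{-k}$ is an isometry, the $f$-orbits of $x$ and $\nu x'$ also stay at bounded distance. Theorem \ref{tHandel} gives $x=\nu x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TA}]
Let $\Psi:\Q^\A\to\Q^d$ be an isomorphism with $\Psi A=L^n\Psi$. Dividing $\Psi$ by an integer, we may assume $\Z^d\subseteq\Psi\Lambda$. Then $\Psi^{-1}$ induces a finite covering $\T^d\to\R^\A/\Lambda$ which intertwines $L^n$ and $A$.

The preimage of the surface given by Theorem \ref{tembed} is a finite disjoint union of closed surfaces, permuted by $L^n$. Each component is a finite cover of $S$, so it is orientable and has genus at least two. Its fundamental group maps onto a finite index subgroup of $\Z^d$. A power of $L^n$ preserves it and acts on it as a lift of a power of the pseudo-Anosov map. Such a lift is again pseudo-Anosov.
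\end{proof}

Finally, we explain the obstruction mentioned in the Introduction. Suppose that $u=1$ and that $L^n$ preserves a closed orientable surface of genus at least two. The restriction is expansive, so it is conjugate to a pseudo-Anosov map by the theorem of Hiraide and Lewowicz \cite{Hd,Le}. It therefore has a singular point with at least three unstable prongs. Short initial segments of these prongs lie in the local unstable manifold of that point for $L^n$. This manifold is an arc, which is a contradiction. The case $s=1$ follows by considering $L^{-1}$.

\end{document}
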